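# Finiteness of equilibrium states for Hölder matrix cocycles, and the sharp bound for the singular value function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the norm and singular value potentials of every Hölder matrix cocycle over a subshift of finite type have finitely many ergodic equilibrium states, provided the pressure is finite. Each is Bernoulli up to a period. No bunching, irreducibility or invertibility is assumed. For invertible cocycles that are one-sided or fibre-bunched we find the maximal number of ergodic equilibrium states. The locally constant case of this result proves a conjecture of Käenmäki–Morris and Bochi–Morris. For general two-sided cocycles we show that no bound in terms of the dimension exists.

## 1. Introduction

Let $S$ be a finite alphabet and $\Sigma\subset S^{\mathbb Z}$ a subshift of finite type, defined by forbidden two-letter words, with shift $\sigma$. A *cocycle* is a Hölder map $A:\Sigma\to M_d(\mathbb R)$. Put $A^n(x)=A(\sigma^{n-1}x)\cdots A(x)$. For an invariant probability measure $\mu$ let
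$$\lambda_1(A,\mu)=\inf_{n\ge1}\frac1n\int\log\|A^n\|\,d\mu\in[-\infty,\infty).$$
Given cocycles $A_1,\dots,A_k$ of dimensions $d_1,\dots,d_k$ and numbers $\beta_j>0$, an *equilibrium state* is an invariant measure that maximises
$$h(\mu)+\sum_{j=1}^k\beta_j\lambda_1(A_j,\mu).\tag{1}$$
The maximum is attained, by upper semicontinuity. We always assume that it is not $-\infty$. An additive Hölder potential $\psi$ can be included by multiplying $A_1$ by $e^{\psi/\beta_1}$.

The main example is Falconer's singular value function
$$\varphi^s(M)=\|\wedge^{\lfloor s\rfloor}M\|^{1-t}\,\|\wedge^{\lceil s\rceil}M\|^{t},\qquad t=s-\lfloor s\rfloor,\quad 0\le s\le d.$$
Its equilibrium states are the candidates for measures of maximal dimension on self-affine sets and non-conformal repellers. We study how many ergodic equilibrium states there can be.

### Known results

Suppose first that the cocycles are locally constant over a full shift. For $k=1$, Feng and Käenmäki [FK] showed that there are at most $d_1$ ergodic equilibrium states. For invertible matrices, Bochi and Morris [BM] proved that there are at most $\prod_jd_j$, all fully supported. This answered Käenmäki's finiteness question for $\varphi^s$, with the bound $\binom d{\lfloor s\rfloor}\binom d{\lceil s\rceil}$ for non-integer $s$.

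Käenmäki and Morris [KM] constructed examples with $(d-\lfloor s\rfloor)\binom d{\lfloor s\rfloor}$ ergodic equilibrium states. They proved that this is the maximum for $d\le3$ and for triangular matrices, and conjectured that it is the maximum in general; see also [BM, Conjecture 7.1]. Morris [M] proved that, in the invertible locally constant case, ergodic equilibrium states are *Bernoulli up to a period*. This means that they are isomorphic to the product of a (possibly trivial) Bernoulli shift and a cyclic permutation.

For Hölder cocycles, apart from cases that reduce to additive potentials, the results known to me require holonomies.

- Uniqueness holds for typical fibre-bunched cocycles (Park [P]), and for norm potentials of irreducible strongly bunched cocycles (Bochi–Garibaldi [BG]).
- The norm potential of a $GL_2(\mathbb R)$-cocycle with Hölder canonical holonomies has at most two ergodic equilibrium states (Butler–Park [BP]).
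- The Bernoulli property was proved in fibre-bunched settings with a unique equilibrium state by Call–Park [CP] and Mohammadpour–Varandas [MV].

### New results

**Theorem A.** *For arbitrary cocycles $A_j:\Sigma\to M_{d_j}(\mathbb R)$ and numbers $\beta_j>0$, the functional (1) has finitely many ergodic equilibrium states. Each is Bernoulli up to a period.*

A cocycle is *one-sided* if it depends only on $(x_n)_{n\ge0}$. An invertible cocycle is *fibre-bunched* if there is $\theta<1$ such that $\|A(x)-A(y)\|\le C\theta^n$ whenever $x_i=y_i$ for $|i|<n$, and $\theta^m\sup_x\|A^m(x)\|\,\|A^m(x)^{-1}\|<1$ for some $m$.

**Theorem B.** *Let $\Sigma$ be irreducible, and consider invertible cocycles that are one-sided or fibre-bunched.*

1. *The functional (1) has at most $\prod_jd_j$ ergodic equilibrium states, and all are fully supported.*
2. *For a $d$-dimensional cocycle $A$ and non-integer $s\in(0,d)$, the potential $\varphi^s(A^n)$ has at most $(d-\lfloor s\rfloor)\binom d{\lfloor s\rfloor}$ ergodic equilibrium states.*

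The bound in part 2 is attained by the examples of [KM], so the conjecture above is true. One-sided cocycles need no bunching, so the theorem applies to every transitive $C^{1+\alpha}$ repeller. Recall that the Lyapunov dimension of an ergodic measure $\mu$ on a repeller of $f$ is the solution $s\in[0,d]$ of $h(\mu)+\lim\frac1n\int\log\varphi^s((Df^n)^{-1})\,d\mu=0$.

**Corollary.** *A transitive repeller of a $C^{1+\alpha}$ map of a $d$-manifold carries at most $d\binom{d-1}{\lfloor (d-1)/2\rfloor}$ ergodic measures of maximal Lyapunov dimension. All are fully supported on the repeller.*

For general invertible cocycles, both the bound and the full support in Theorem B fail.

**Theorem C.** *For every $m\ge2$ there is a cocycle $A:\{1,\dots,m\}^{\mathbb Z}\to SL_2(\mathbb R)$ for which the ergodic maximisers of $h(\mu)+\lambda_1(A,\mu)$ are exactly the $m$ Dirac masses at the fixed points.*

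### Method

We follow the strategy of Morris [M]. He passes to exterior powers to make the top exponents simple, glues words using products that are nearly of rank one, and finishes with a dichotomy for mixing coefficients. Three further steps make this strategy work without holonomies and turn it into a counting method.

- An entropy argument shows that two equilibrium states coincide if their orbit segments can be glued on sets of positive measure (§2). It is in the spirit of Lanford–Ruelle [LR].
- Every Hölder cocycle can be represented as a *locally constant* cocycle of operators whose long products are close to finite rank (§3). The Banach space is a symbolic version of the anisotropic spaces of Gouëzel–Liverani [GL].
- Equilibrium states that cannot be glued produce a chain of invariant subspaces, and compactness bounds the length of the chain (§5).

**Notation.** Write $\Omega=S^{\mathbb Z}=\Omega^-\times\Omega^+$ and $x=x^-.x^+$, where $x^+=(x_n)_{n\ge0}$. Let $x[s,t)$ be the word $x_s\cdots x_{t-1}$, and let $[w]=\{x:x[0,|w|)=w\}$.

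## 2. A switching lemma

A *weight* is a function $\Phi$ from finite words to $[0,\infty)$ with $\Phi(\emptyset)=1$ and $\Phi(ww')\le\Phi(w)\Phi(w')$. Put
$$P(\Phi)=\lim_n\frac1n\log\sum_{|w|=n}\Phi(w),\qquad \Lambda(\Phi,\mu)=\inf_n\frac1n\int\log\Phi(x[0,n))\,d\mu(x).$$
The subadditive variational principle [CFH] states that $P(\Phi)=\sup_\mu\big(h(\mu)+\Lambda(\Phi,\mu)\big)$. The maximisers are the equilibrium states of $\Phi$.

For a Borel set $D\subset\Omega$ and $L\ge1$ let
$$W_L(D)=\{x[0,n):\ n\ge L,\ x\in D,\ \sigma^nx\in D\}.$$

**Definition.** Measures $\mu,\nu$ *can be glued through* a finite set of words $\mathcal C$ if there are $D,D'$ with $\mu(D),\nu(D')>0$, an integer $L$ and $\delta\in(0,1]$ with the following property. Whenever $w_1,\dots,w_{2r}$ lie alternately in $W_L(D)$ and $W_L(D')$, there are *connectors* $c_i\in\mathcal C$ with
$$\Phi(w_1c_1w_2\cdots c_{2r-1}w_{2r})\ge\delta^r\prod_i\Phi(w_i).$$

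**Lemma 2.1.** *Let $P(\Phi)$ be finite, and let $\mu,\nu$ be ergodic equilibrium states of $\Phi$ that can be glued through $\mathcal C$. Then $\mu=\nu$, this measure is Bernoulli up to a period, and $\mu([c])>0$ for some $c\in\mathcal C$.*

*Proof.* Multiplying $\Phi(w)$ by $e^{-|w|P(\Phi)}$ and changing $\delta$, we may assume $P(\Phi)=0$. Let $X,Y$ be independent random sequences with laws $\mu,\nu$. Let $\rho_c$ be the law of $Y^-.\,cX^+$. We first prove:
$$\text{for some }c\in\mathcal C,\ \rho_c\text{ is not singular to }\mu+\nu.\tag{2}$$

Suppose not. Put $q=\mu(D)\nu(D')$ and $m=\max_{c\in\mathcal C}|c|$, and fix $\varepsilon\in(0,1)$. There is a set $E$, depending only on the coordinates in some interval $[-R,R]$ with $R\ge1$, such that
$$(\mu+\nu)(E)\le\varepsilon,\qquad\sum_c\rho_c(\Omega\setminus E)\le q/2.$$
Put $p=\varepsilon/(8R+4m)$. Below, $n\to\infty$ with all these quantities fixed.

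*Step 1: random interleaving.* At each time $t\in\{L,2L,\dots,(n-1)L\}$ toss an independent coin with success probability $p$. Call $t$ a *cut* if its coin succeeds, $\sigma^tX\in D$ and $\sigma^tY\in D'$. Let $\Gamma=\{t_1<\dots<t_r\}$ be the set of cuts, so that $\mathbb Er\le np$. Put $t_0=0$, $t_{r+1}=nL$, $X_i=X[t_i,t_{i+1})$ and $Y_i=Y[t_i,t_{i+1})$.

Glue $X_1,Y_1,\dots,X_{r-1},Y_{r-1}$ into a word $Z$, choosing connectors as in the definition by a fixed rule. Then $|Z|\le2n(L+m)$. Put
$$\Xi=(X[0,nL),\,Y[0,nL),\,\Gamma),\qquad O=(X_0,Y_0,Z,X_r,Y_r).$$
Here $Z$ is empty if $r\le1$, and the last two entries of $O$ are taken to be empty if $r=0$. The tuple $O$ is a function of $\Xi$.

*Step 2: a lower bound for the conditional entropy $H(\Xi\mid O)$.* Let $\Phi(O)$ be the product of the weights of the five entries. Then
$$\Phi(O)\ge\delta^r\,\Phi(X[0,nL))\,\Phi(Y[0,nL)).$$
The sum of $\Phi(O)$ over all possible values of $O$ is at most $e^{o(n)}$. So Jensen's inequality gives $H(O)+\mathbb E\log\Phi(O)\le o(n)$. Since $\mu$ is an equilibrium state,
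$$H(X[0,nL))+\mathbb E\log\Phi(X[0,nL))\ge nL\big(h(\mu)+\Lambda(\Phi,\mu)\big)=0,$$
and the same holds for $Y$. Also $H(\Gamma\mid X,Y)\ge\mathbb Er\,\log(1/p)$. Combining these,
$$H(\Xi\mid O)=H(\Xi)-H(O)\ge\mathbb Er\,\log(\delta/p)-o(n).\tag{3}$$

*Step 3: an upper bound.* Let $J$ be the set of positions in $Z$ immediately following $Y_1,\dots,Y_{r-2}$. The pair $(O,J)$ determines $r$. Together with the list of connectors it determines $\Xi$, because $|X_i|=|Y_i|$. Hence
$$H(\Xi\mid O)\le H(J\mid O)+2np\log|\mathcal C|.\tag{4}$$

Let $F$ be the set of positions $s$ such that the window $[s-R,s+R]$ lies in $Z$ and shows a pattern of $E$. Given $O$, consider the random set that contains each position of $F$ with probability $p/\varepsilon$ and each other position with probability $p$, independently. The entropy of $J$ is at most its cross-entropy with this distribution. Since $-\log(1-a)\le2a$ for $0\le a\le1/2$,
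$$H(J\mid O)\le\mathbb E\Big[r\log\frac1p-|J\cap F|\log\frac1\varepsilon+\frac{2p}\varepsilon|F|+2p|Z|\Big].\tag{5}$$

At most $2r(2R+m)$ windows fail to lie inside a single $X_i$ or $Y_i$. Thus $\mathbb E|F|\le nL\varepsilon+2np(2R+m)$, and so $(2p/\varepsilon)\,\mathbb E|F|\le3npL$.

Fix a coin time $t$. With probability at least $q/2$ we have $\sigma^tX\in D$, $\sigma^tY\in D'$, and $(\sigma^tY)^-.\,c(\sigma^tX)^+\in E$ for all $c\in\mathcal C$. Independently, with probability at least $p(1-2Rp)\ge p/2$, the coin at $t$ succeeds and no other coin within distance $R$ does. If both events occur, then $t$ is a cut, and it yields an element of $J\cap F$ unless it is the first or last cut. Hence
$$\mathbb E|J\cap F|\ge(n-1)pq/4-2.$$

Insert these bounds in (3)–(5), divide by $np$ and let $n\to\infty$. The terms in $\log(1/p)$ cancel, leaving
$$\frac q4\log\frac1\varepsilon\le\log\frac1\delta+2\log|\mathcal C|+7L+4m.$$
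This is false for small $\varepsilon$, which proves (2).

*Step 4: consequences.* Take $c$ as in (2). For $\rho_c$, almost every point is backward generic for $\nu$ and forward generic for $\mu$. So (2) forces $\mu=\nu$. Since $\rho_c([c])=1$, it also gives $\mu([c])>0$.

Let $b(n)\in[0,1]$ be the total variation distance between the $\mu$-law of $(x^-,(\sigma^nx)^+)$ and the product of its marginals. This is the coefficient of absolute regularity, and (2) implies $b(|c|)<1$.

Berbee's theorem ([Be]; see also [Br, §4]) states that, for a stationary ergodic process with $b(n)<1$ for some $n$, the space splits into finitely many sets, say $e$, which are permuted cyclically by $\sigma$ and on each of which the process of $e$-blocks is absolutely regular (weak Bernoulli). By [FO], $\sigma^e$ is Bernoulli on each set. The system is determined up to isomorphism by $e$ and this return map. By Ornstein's isomorphism theorem it is therefore the product of a Bernoulli shift and the rotation of $\mathbb Z/e\mathbb Z$. ∎

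## 3. Hölder cocycles as locally constant operator cocycles

Extend each cocycle $A$ to a Hölder map on $\Omega$ that vanishes whenever $x_0x_1$ is forbidden. If $A$ is one-sided, choose a one-sided extension. Invariant measures not carried by $\Sigma$ then have $\lambda_1=-\infty$, so the equilibrium states do not change.

Fix $\tau\in(0,1)$ such that each cocycle under consideration satisfies $\|A(x)-A(y)\|\le C\tau^{2n}$ whenever $x_i=y_i$ for $|i|<n$. Give $\Omega^\pm$ the metric $\tau^n$, where $n$ is the number of consecutive agreeing symbols counted from the origin. Lipschitz spaces are normed by the supremum norm plus the Lipschitz constant. This norm is submultiplicative for pointwise products.

For a word $w$ and $(x,y)\in\Omega^-\times\Omega^+$ put
$$K_w(x,y)=A^{|w|}(x.wy),\qquad N(w)=\|K_w\|_{\mathrm{Lip}(\Omega^+,\,\mathrm{Lip}(\Omega^-,M_d))}.$$
For a letter $a$, the mixed second differences of $K_a$ are bounded by a constant times
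$$\min\{d(x,x'),d(y,y')\}^2\le d(x,x')\,d(y,y'),$$
so $N(a)<\infty$. The identity $K_{ww'}(x,y)=K_{w'}(xw,y)K_w(x,w'y)$ shows that $N$ is a weight.

Let $\mathcal G$ be the space of Lipschitz functions from $\Omega^-$ to row vectors of length $d$. Let $\mathcal B=\mathrm{Lip}(\Omega^+,\mathcal G^*)$, and define operators on $\mathcal B$ by
$$(T_w\xi)(y)[g]=\xi(wy)\big[x\mapsto g(xw)K_w(x,y)\big].$$
The same identity gives $T_{ww'}=T_{w'}T_w$. Moreover
$$\sup_{[w]}\|A^{|w|}\|\le\|T_w\|\le N(w).\tag{6}$$
For the first inequality take $\xi(y)[g]=g(x)e$, with a fixed point $x$ and vector $e$, and test $T_w\xi$ on constant functions.

**Lemma 3.1.** *For every invariant $\mu$ we have $\Lambda(N,\mu)=\lambda_1(A,\mu)$. If $\mu$ is ergodic and $\lambda'>\lambda_1(A,\mu)$, then for almost every $x$,*
$$N(x[s,t))\le e^{(t-s)\lambda'+o(n)}\quad\text{uniformly for }-n\le s\le t\le n.$$

*Proof.* Fix $\ell\ge1$ and $\varepsilon>0$. Put $f=\ell^{-1}\log(\|A^\ell\|+\varepsilon)$ and $f_n=\sum_{i<n}f\circ\sigma^i$. Splitting $A^n$ into blocks of length $\ell$ and averaging over the $\ell$ offsets gives $\log\|A^n\|\le f_n+O(1)$. Let $\bar A(w)=\sup_{[w]}\|A^{|w|}\|$. By uniform continuity of $f$, we have $\log\bar A(x[0,n))\le f_n(x)+o(n)$ uniformly in $x$.

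Expand the first and mixed second differences of the product $K_w$ by telescoping. In each term at most two factors are differenced. Hence
$$N(w)\le C|w|^2\max\bar A(w_1)\bar A(w_2)\bar A(w_3),$$
where $w_1,w_2,w_3$ are the possibly empty pieces left after deleting at most two letters of $w$. It follows that $\log N(x[0,n))\le f_n(x)+o(n)$ uniformly.

The infimum of $\int f\,d\mu$ over $\ell$ and $\varepsilon$ is $\lambda_1(A,\mu)$. Integration and (6) give the first claim. Birkhoff's theorem gives the second. ∎

Write $T^{(j)}_w$, $N_j$, $\mathcal B_j$ for the objects attached to $A_j$. By (6) and Lemma 3.1, the equilibrium states of (1) are those of the weight
$$\Phi(w)=\prod_j\|T^{(j)}_w\|^{\beta_j}.$$
Gluing will always refer to this weight.

**Lemma 3.2.** *For any words $w_1,w_2,w_3$ there are $z\in[w_2]$ and linear maps $Q:\mathcal B\to\mathbb R^d$, $Q':\mathbb R^d\to\mathcal B$ such that $\|Q\|\le N(w_1)$, $\|Q'\|\le N(w_3)$ and*
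$$\|T_{w_1w_2w_3}-Q'A^{|w_2|}(z)Q\|\le4(\tau^{|w_1|}+\tau^{|w_3|})\,N(w_1)N(w_2)N(w_3).$$

*Proof.* Fix $o^\pm\in\Omega^\pm$ and put
$$(C_w\xi)(y)[g]=\xi(wo^+)\big[x\mapsto g(o^-w)K_w(x,y)\big].$$
The Lipschitz norm of $y\mapsto\xi(wy)-\xi(wo^+)$ is at most $2\tau^{|w|}\|\xi\|$, and similarly for $x\mapsto g(xw)-g(o^-w)$. So $\|C_w\|\le N(w)$ and $\|T_w-C_w\|\le4\tau^{|w|}N(w)$. Thus $C_{w_3}T_{w_2}C_{w_1}$ approximates $T_{w_1w_2w_3}$ with the stated error. By substitution, $(C_{w_3}T_{w_2}C_{w_1}\xi)(y)[g]$ equals
$$\xi(w_1o^+)\big[x\mapsto g(o^-w_3)\,K_{w_3}(o^-w_1w_2,y)\,K_{w_2}(o^-w_1,w_3o^+)\,K_{w_1}(x,w_2w_3o^+)\big].$$
This operator is $Q'A^{|w_2|}(z)Q$, where $z=o^-w_1.w_2w_3o^+$ and, for row vectors $\eta$ and column vectors $e$,
$$\eta\,Q\xi=\xi(w_1o^+)\big[\eta K_{w_1}(\cdot,w_2w_3o^+)\big],\qquad(Q'e)(y)[g]=g(o^-w_3)K_{w_3}(o^-w_1w_2,y)e.$$
The bounds on $Q$ and $Q'$ follow from these formulas. ∎

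## 4. Simple top exponents

Call an ergodic measure *simple for $A$* if its first two Lyapunov exponents satisfy $\lambda_1>\lambda_2$. We set $\lambda_2=-\infty$ if $d=1$.

For each $w$ with $T_w\ne0$ let $\widehat T_w=T_w/\|T_w\|$. Choose unit vectors $u_w\in\mathcal B$ and $v_w\in\mathcal B^*$ for which
$$\epsilon(w)=\|\widehat T_w-u_w\otimes v_w\|$$
is within $e^{-|w|}$ of its infimum. Here $(u\otimes v)\xi=v(\xi)u$.

**Lemma 4.1.** *Let $\mu$ be simple for $A$, and put $\lambda=\lambda_1(A,\mu)$. There are measurable maps $u,v$ into separable subsets of the unit spheres of $\mathcal B,\mathcal B^*$ such that, for almost every $x$:*

1. *$\epsilon(x[0,n))\to0$ and, up to signs, $u_{x[-n,0)}\to u(x)$ and $v_{x[0,n)}\to v(x)$;*
2. *$T_{x_0}u(x)$ is a nonzero multiple of $u(\sigma x)$, and $v(\sigma x)T_{x_0}$ is a nonzero multiple of $v(x)$;*
3. *$\|T_{x[0,n)}u(x)\|=e^{n\lambda+o(n)}$ and $v(x)(u(x))\ne0$.*

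*Proof.* Let $w$ be $x[0,n)$ or $x[-n,0)$. By Kingman's theorem, $\|T_w\|=e^{n\lambda+o(n)}$. Choose $\lambda''\in((\lambda_1+\lambda_2)/2,\lambda)$, and then $\lambda'>\lambda$ with
$$\lambda'+\tfrac13\log\tau<\lambda,\qquad\tfrac13(2\lambda'+\lambda'')<\lambda.$$
Split $w$ into three parts of length $n/3+O(1)$ and apply Lemma 3.2. The second singular value of $A^{|w_2|}(z)$ is at most $\|\wedge^2A^{|w_2|}(z)\|^{1/2}$. By Lemma 3.1 for $\wedge^2A$, this is at most $e^{n\lambda''/3+o(n)}$. Also $N(w_i)\le e^{n\lambda'/3+o(n)}$. Hence $\widehat T_w$ is exponentially close to an operator of rank one, and $\epsilon(w)$ decays exponentially.

Next we argue as in Raghunathan [R]. Write $u_n=u_{x[-n,0)}$. We have
$$\widehat T_{x[-n-1,0)}=e^{o(n)}\,\widehat T_{x[-n,0)}T_{x_{-n-1}}.$$
Apply both sides to a vector of norm at most $2$ on which $v_{x[-n-1,0)}$ equals $1$. This shows that $u_{n+1}$ is exponentially close to the line $\mathbb Ru_n$, and hence to $\pm u_n$. Choosing signs successively gives a measurable limit $u(x)$. The same argument for adjoints gives $v(x)$, with exponentially fast convergence. The ranges are separable because there are countably many words. This proves 1.

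Put $\phi(x)=\log\|T_{x_0}u(x)\|$. The functions
$$\log\|T_{x_0}\widehat T_{x[-n,0)}\|=\log\|T_{x[-n,1)}\|-\log\|T_{x[-n,0)}\|$$
are uniformly bounded above and converge to $\phi$ almost everywhere. The Cesàro means of their integrals tend to $\lambda$. Fatou's lemma gives $\int\phi\,d\mu\ge\lambda$.

In particular $T_{x_0}u(x)\neq0$. Since $T_{x_0}\widehat T_{x[-n,0)}$ is a multiple of $\widehat T_{x[-n,1)}$, this vector is proportional to $u(\sigma x)$. Therefore $\log\|T_{x[0,n)}u(x)\|=\sum_{i<n}\phi(\sigma^ix)$. The growth rate of this sum is $\int\phi\,d\mu$, which cannot exceed $\lambda$ and so equals $\lambda$.

If $v(x)(u(x))=0$, then
$$\|\widehat T_{x[0,n)}u(x)\|\le|v_{x[0,n)}(u(x))|+\epsilon(x[0,n))$$
would decay exponentially, which it does not. This proves 3.

Finally, $v(\sigma x)T_{x_0}$ does not vanish on $u(x)$. Since $\widehat T_{x[1,n)}T_{x_0}$ is a multiple of $\widehat T_{x[0,n)}$, this functional is proportional to $v(x)$. This proves 2. ∎

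Call $\mu$ *simple* if it is simple for every $A_j$. Let $\mathcal U_\mu$ and $\mathcal V_\mu$ be the supports, in the norm topology, of the laws of $(u_j(x))_j$ and $(v_j(x))_j$. By separability these tuples lie in the supports almost surely.

For simple $\mu,\nu$ write $\mu\to\nu$ if there are $(u_j)\in\mathcal U_\mu$, $(v_j)\in\mathcal V_\nu$ and a word $c$ such that
$$v_j(T^{(j)}_cu_j)\ne0\quad\text{for all }j.$$
By Lemma 4.1(3), we always have $\mu\to\mu$.

**Lemma 4.2.** *If $\mu\to\nu$ and $\nu\to\mu$, then $\mu$ and $\nu$ can be glued.*

*Proof.* We work on invariant sets of full measure on which Lemma 4.1 holds. Say that $c$ *connects* $D$ to $D'$ if $v_j(y)(T_c^{(j)}u_j(x))\ne0$ for all $x\in D$, $y\in D'$ and $j$. By continuity of the pairing, some word $c$ connects a set $D_1$ to a set $D_1'$, and some $c'$ connects $D_2'$ to $D_2$, where $\mu(D_i),\nu(D_i')>0$.

By ergodicity there are words $e,e'$ such that
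$$D=D_1\cap\sigma^{|e|}(D_2\cap[e]),\qquad D'=D_2'\cap\sigma^{|e'|}(D_1'\cap[e'])$$
have positive measure. Replace $c$ by $ce'$ and $c'$ by $c'e$. By Lemma 4.1(2), $c$ now connects $D$ to $D'$, and $c'$ connects $D'$ to $D$.

Choose a value $(u_j,v_j)_j$ that is taken on $D$ and lies in the support of its law under $\mu|_D$. Choose $(u'_j,v'_j)_j$ similarly for $D'$. Let $a>0$ be the least of the numbers $|v'_j(T^{(j)}_cu_j)|$ and $|v_j(T^{(j)}_{c'}u'_j)|$. Let $M\ge1$ bound the norms of all $T^{(j)}_c$ and $T^{(j)}_{c'}$. Put $\eta=a/(2M)\le1/2$ and $\varepsilon=a\eta/(4M)$.

By Lemma 4.1(1) and Egorov's theorem, we can shrink $D,D'$ and choose $L$ so that, for all $j$:

- $\widehat T^{(j)}_w$ is within $\varepsilon$ of $\pm u_j\otimes v_j$ for $w\in W_L(D)$;
- $\widehat T^{(j)}_w$ is within $\varepsilon$ of $\pm u'_j\otimes v'_j$ for $w\in W_L(D')$.

Fix $j$ and drop it from the notation. If $\|\xi-u\|\le\eta$, then $|v'(T_c\xi)|\ge a/2$ and $\|T_c\xi\|\le2M$. So for $w\in W_L(D')$,
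$$\widehat T_wT_c\xi=\gamma\xi',\qquad|\gamma|\ge a/2,\quad\|\xi'-u'\|\le4M\varepsilon/a=\eta.$$
The same holds with primed and unprimed objects exchanged.

Take $\xi_0$ with $\|\xi_0\|\le2$ and $v(\xi_0)=1$. For $w_1\in W_L(D)$, the vector $\widehat T_{w_1}\xi_0$ is within $\eta$ of $\pm u$. Induction now gives, for words lying alternately in $W_L(D)$ and $W_L(D')$,
$$\|T_{w_1cw_2c'\cdots cw_{2r}}\|\ge\tfrac14(a/2)^{2r-1}\prod_i\|T_{w_i}\|.$$
Raise this to the power $\beta_j$ and multiply over $j$. ∎

## 5. Proof of Theorem A

### Reduction to simple measures

This step is Morris's reduction [M, §4]. Let $\mu$ be an ergodic equilibrium state. Each $\lambda_1(A_j,\mu)$ is finite; let $\ell_j$ be its multiplicity. Replace $(A_j,\beta_j)$ by $(\wedge^{\ell_j}A_j,\beta_j/\ell_j)$. The new functional is everywhere at most (1), and equals (1) at $\mu$. So $\mu$ is an equilibrium state of the new functional, and it is simple for the new cocycles.

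There are finitely many choices of $(\ell_j)$. It therefore suffices to prove the theorem for the *simple* ergodic equilibrium states of an arbitrary functional (1).

Each such state satisfies $\mu\to\mu$. By Lemmas 4.2 and 2.1 it is Bernoulli up to a period. The same lemmas show that two distinct such states never satisfy both $\mu\to\nu$ and $\nu\to\mu$.

Suppose that there are infinitely many. By Ramsey's theorem, for every $K$ we can then find $K$ of them, ordered so that
$$\mu_i\not\to\mu_l\qquad(1\le i<l\le K).\tag{7}$$
We show that $K$ is bounded.

### A uniform scale

Let $\mathcal E$ be the compact set of all equilibrium states. The terms of (1) are upper semicontinuous, and their sum is a finite constant on $\mathcal E$. So each term is finite and continuous on $\mathcal E$. (Continuity of exponents is also the source of uniformity in [BCS].)

Put $\lambda(\mu)=\sum_j\lambda_1(A_j,\mu)$ and $\Psi=\prod_jN_j$. The functions $\mu\mapsto\frac1m\int\log\Psi(x[0,m))\,d\mu$ are upper semicontinuous. By Lemma 3.1 they decrease to $\lambda$ along $m=2^i$. By Dini's theorem we can fix $m$ such that $80k\,\tau^{m/2}\le1$ and
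$$\frac1m\int\log\Psi(x[0,m))\,d\mu\le\lambda(\mu)+\frac14\log\frac1\tau\qquad(\mu\in\mathcal E).\tag{8}$$

Let $\mathbf T_w=\bigotimes_jT_w^{(j)}$ act on the projective tensor product of the spaces $\mathcal B_j$. For words $w,w'$ of length $m$ put $a(w,w')=\tau^{m/2}\Psi(w)\Psi(w')$. Lemma 3.2, with empty middle word, gives a finite-rank operator $F_{w,w'}$ such that
$$\|\mathbf T_{ww'}-F_{w,w'}\|\le8k\,\tau^m\Psi(w)\Psi(w')\le a(w,w')/10.\tag{9}$$
None of these choices depends on $K$.

### A chain of invariant subspaces

Put $H_0=0$, and let $H_l$ be the closed span of all vectors $\mathbf T_c(\bigotimes_ju_j)$, where $c$ is any word and $(u_j)\in\mathcal U_{\mu_i}$ for some $i\le l$. These subspaces increase with $l$ and are invariant under every $\mathbf T_w$. Let $n_l(w)$ be the norm of the operator induced by $\mathbf T_w$ on $H_l/H_{l-1}$.

For $\mu_l$-almost every $x$, the unit vector $\mathbf u(x)=\bigotimes_ju_j(x)$ lies in $H_l$. By (7), the unit functional $\mathbf v(x)=\bigotimes_jv_j(x)$ annihilates $H_{l-1}$. Using Lemma 4.1(2), we get
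$$n_l(x[0,n))\ge\|\mathbf T_{x[0,n)}\mathbf u(x)\|\cdot|\mathbf v(\sigma^nx)(\mathbf u(\sigma^nx))|.$$
By Lemma 4.1(3), the first factor is $e^{n\lambda(\mu_l)+o(n)}$. The second is bounded away from zero along a subsequence, by Poincaré recurrence. Kingman's theorem gives $\Lambda(n_l,\mu_l)\ge\lambda(\mu_l)$. With (8), this yields
$$\int\log n_l(x[0,2m))\,d\mu_l\ \ge\ 2m\lambda(\mu_l)\ \ge\ \int\log a(x[0,m),x[m,2m))\,d\mu_l\ >\ -\infty.$$
So we can assign to each $l$ a pair $(w,w')$ of words of length $m$ with $n_l(ww')\ge a(w,w')>0$.

Fix such a pair and write $a=a(w,w')$. For each $l$ assigned to it, choose $\xi_l\in H_l$ with $\|\xi_l\|\le1$ and $\operatorname{dist}(\mathbf T_{ww'}\xi_l,H_{l-1})>a/2$. For $i<l$ we have $\mathbf T_{ww'}\xi_i\in H_{l-1}$, so the vectors $\mathbf T_{ww'}\xi_l$ are $a/2$-separated. By (9), the vectors $F_{w,w'}\xi_l$ are $3a/10$-separated.

These vectors lie in the image of the unit ball under $F_{w,w'}$, which is totally bounded. Their number is therefore bounded independently of $K$. There are finitely many pairs $(w,w')$, so $K$ is bounded. This proves Theorem A. ∎

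## 6. Proof of Theorem B

A fibre-bunched cocycle is Hölder cohomologous to a one-sided one, by the following standard argument (cf. [BoV]). Let $px\in\Sigma$ have the same future as $x$ and a past that depends only on $x_0$. The holonomy
$$C(x)=\lim_n A^n(px)^{-1}A^n(x)$$
converges uniformly at an exponential rate. The Hölder constants of the approximants grow at most exponentially, so $C$ is Hölder. The cocycle $C(\sigma x)A(x)C(x)^{-1}=\lim_n A^n(p\sigma x)^{-1}A^{n+1}(px)$ is one-sided.

We may therefore work on the one-sided shift $\Sigma^+$. We identify its invariant measures with their natural extensions. An irreducible one-sided subshift of finite type $Y$ has the following property:
$$\text{every nonempty open set }O\text{ with }\sigma O\subset O\text{ equals }Y.\tag{10}$$

### 6.1. A connected algebraic hull

A *cover* is a bounded-to-one factor map $\pi:Y\to\Sigma^+$ from such a shift $Y$. Covers preserve entropy, and every ergodic measure has an ergodic lift. So it suffices to prove Theorem B on a cover. The next lemma is a Hölder version of Zimmer's algebraic hull [Z]. All representations below are real and algebraic.

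**Lemma 6.1.** *There are a cover $\pi:Y\to\Sigma^+$, a Zariski-connected algebraic subgroup $G\subset\prod_jGL_{d_j}(\mathbb R)$, and a Hölder map $\Theta:Y\to G$ that is Hölder cohomologous to $(A_j\circ\pi)_j$, with the following property. For every representation $\rho$ of $G$, every Hölder family of subspaces satisfying $\rho(\Theta(y))U(y)=U(\sigma y)$ is constant and $G$-invariant.*

*Proof.* Consider all Zariski-closed subgroups into which the cocycle can be Hölder conjugated on some cover. By the descending chain condition there is a minimal one, $G$. Let $Y$ and $\Theta$ be the corresponding cover and cocycle.

Let $G^0$ be the Zariski identity component of $G$. The map $y\mapsto\Theta(y)G^0$ is locally constant, so after recoding it depends only on $y_0$. The skew product $(y,\gamma)\mapsto(\sigma y,\Theta(y)\gamma)$ on $Y\times G/G^0$ is then a subshift of finite type. Every edge of its graph lies on a cycle: complete it to a loop in the base and repeat that loop. So the graph is a disjoint union of irreducible components, and each of them covers $Y$.

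For a section $\iota:G/G^0\to G$, the conjugated cocycle $\iota(\Theta(y)\gamma)^{-1}\Theta(y)\iota(\gamma)$ takes values in $G^0$. By minimality, $G=G^0$.

Now let $U$ be an invariant family, and let $y_*$ have a dense forward orbit. The orbit $\mathcal O=\rho(G)U(y_*)$ is a locally closed submanifold of the Grassmannian, and the orbit map $G\to\mathcal O$ is a submersion [Z, §3.1]. We have $U(Y)\subset\overline{\mathcal O}$, so $U^{-1}(\mathcal O)$ is open. By (10) it equals $Y$.

Since $Y$ is compact and totally disconnected, smooth local sections of the orbit map give a Hölder map $C:Y\to G$ with $U(y)=\rho(C(y))U(y_*)$. The cocycle $C(\sigma y)^{-1}\Theta(y)C(y)$ takes values in the stabiliser of $U(y_*)$. By minimality this stabiliser is $G$. ∎

### 6.2. Uniqueness for irreducible representations

**Proposition 6.2.** *Let $\rho_j:G\to GL(V_j)$ be finitely many irreducible representations, and let $\beta_j>0$. The functional (1) for the cocycles $\rho_j\circ\Theta$ has a unique equilibrium state, and it is fully supported on $Y$.*

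*Proof.* In this proof write $A_j=\rho_j\circ\Theta$, and apply §3 to these cocycles. The kernels $K_w^{(j)}$ depend only on $y$. For $y\in Y$ they vanish unless $wy\in Y$.

*Step 1: typical words have bounded distortion.* Let $\mu$ be ergodic. We claim that there are a set $D$ with $\mu(D)>0$ and a constant $R$ such that
$$N_j(x[0,n))\le R\,\|A_j^n(x)\|\qquad\text{for all }j,\text{ whenever }x,\sigma^nx\in D.\tag{11}$$

Fix $j$ and drop it from the notation. Let $\lambda=\lambda_1(A,\mu)$, let $E(x)$ be the top Oseledets space, and choose $\varepsilon>0$ with $\tau e^{2\varepsilon}<1$. By Oseledets' theorem and Lemma 3.1, there are a set $D$ of measure arbitrarily close to $1$ and a constant $R_0$ such that, for $x\in D$ and all $n\ge0$,
$$\|A^n(x)\|\le R_0\|A^n(x)|_{E(x)}\|,\qquad\|A^n(\sigma^{-n}x)^{-1}|_{E(x)}\|\le R_0e^{-n(\lambda-\varepsilon)},$$
$$N(x[-n,0))\le R_0e^{n(\lambda+\varepsilon)}.$$
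If $x,\sigma^nx\in D$ and $0\le i\le n$, it follows that
$$\|A^i(x)\|\le R_0^2\,e^{-(n-i)(\lambda-\varepsilon)}\|A^n(x)\|.$$

Telescoping gives
$$K_{x[0,n)}(y)-A^n(x)=\sum_{i=0}^{n-1}K_{x[i+1,n)}(y)\,\big[A(x[i,n)y)-A(\sigma^ix)\big]\,A^i(x).$$
As a function of $y$, the bracket has Lipschitz norm $O(\tau^{n-i})$. So the $i$th term has Lipschitz norm $O\big((\tau e^{2\varepsilon})^{n-i}\big)\|A^n(x)\|$. Summing over $i$, and intersecting the sets $D$ over $j$, proves (11).

*Step 2: connectors.* Fix an admissible word $b$. Let $\mathcal F$ be the set of tuples of maps $F_j:Y\to\operatorname{End}(V_j)$ that have Lipschitz norm at most $1$ and satisfy $\max_y\min_j\|F_j(y)\|\ge1/R$. It is compact in the uniform topology.

We claim that there are $\delta>0$ and a finite set $\mathcal C$ of words, all containing $b$, with the following property. For every $(F_j)\in\mathcal F$, every $z\in Y$ and all nonzero covectors $g_j\in V_j^*$, some $c\in\mathcal C$ satisfies $cz\in Y$ and
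$$\|g_j\,A_j^{|c|}(cz)\,F_j(cz)\|\ge\delta\|g_j\|\qquad\text{for all }j.\tag{12}$$
By homogeneity and compactness, it suffices to find for each choice of data one word $c$ containing $b$ for which all the left sides are nonzero.

Choose $e_j\in V_j$ such that $f(y)=\bigotimes_jF_j(y)e_j$ is not identically zero. Put $\mathbf A=\bigotimes_jA_j$ and
$$U(z)=\operatorname{span}\{\mathbf A^{|c|}(cz)f(cz):\ c\text{ contains }b,\ cz\in Y\}.$$
This family is not identically zero, and $\mathbf A(z)U(z)\subset U(\sigma z)$. The set where $\dim U$ is maximal is open. It is forward invariant because $\mathbf A$ is invertible. By (10), $\dim U$ is constant. Hence $U$ is locally spanned by Hölder sections and is an invariant Hölder family. By Lemma 6.1 it is a constant $G$-invariant subspace.

By construction $U$ contains a nonzero pure tensor $\bigotimes_jf_j$. Each regular function $\gamma\mapsto g_j(\rho_j(\gamma)f_j)$ on $G$ is nonzero, by irreducibility of $\rho_j$. Their product is nonzero because $G$ is an irreducible variety; this is the argument used in [BM] and [M, §6]. So $\bigotimes_jg_j$ does not annihilate $U=U(z)$. This gives the required word $c$.

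*Step 3: gluing.* Let $\mu,\nu$ be ergodic equilibrium states. Take sets $D,D'$ for them from Step 1, with a common constant $R$. By (11), every $w\in W_1(D)\cup W_1(D')$ satisfies $(K^{(j)}_w/N_j(w))_j\in\mathcal F$.

Given such words $w_1,\dots,w_{2r}$, choose $y\in Y$ and unit covectors $\eta_j$ with $\|\eta_jK^{(j)}_{w_{2r}}(y)\|\ge N_j(w_{2r})/R$. We choose the connectors from right to left. Suppose that $w'=w_{i+1}c_{i+1}\cdots w_{2r}$ has been built, and that $g_j=\eta_jK^{(j)}_{w'}(y)\neq0$ for all $j$. Then $w'y\in Y$. Apply (12) with $z=w'y$ and $F_j=K^{(j)}_{w_i}/N_j(w_i)$. It gives $c_i\in\mathcal C$ with
$$\|\eta_jK^{(j)}_{w_ic_iw'}(y)\|\ge\delta N_j(w_i)\,\|\eta_jK^{(j)}_{w'}(y)\|\qquad\text{for all }j.$$
By (6), the final word $w$ satisfies $\|T^{(j)}_w\|\ge R^{-1}\delta^{2r-1}\prod_i\|T^{(j)}_{w_i}\|$.

So $\mu$ and $\nu$ can be glued through $\mathcal C$. Lemma 2.1 gives $\mu=\nu$ and $\mu([b])>0$. The word $b$ was arbitrary, and almost every ergodic component of an equilibrium state is an equilibrium state. ∎

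### 6.3. Counting

We use the standard fact that, for an ergodic measure, a block triangular cocycle has the same Lyapunov exponents as its block diagonal part.

*Proof of Theorem B(1).* Take a composition series of each $G$-module $\mathbb R^{d_j}$. Let $\mu$ be an ergodic equilibrium state. For each $j$ choose a composition factor $\rho_j$ whose top exponent at $\mu$ is that of the whole cocycle. The functional for $(\rho_j\circ\Theta)_j$ is at most (1), with equality at $\mu$. So $\mu$ is the fully supported measure that Proposition 6.2 attaches to $(\rho_j)_j$. There are at most $\prod_jd_j$ such tuples. ∎

*Proof of Theorem B(2).* Apply Lemma 6.1 to $A$. Replace $\mathbb R^d$ by the direct sum $V$ of its $G$-composition factors. This does not change Lyapunov exponents. The Zariski closure $\bar G$ of the image of $G$ in $GL(V)$ is Zariski connected and reductive. Irreducible representations of $\bar G$ remain irreducible as representations of $G$.

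We use the following standard facts about such groups [BQ, Chapters 6 and 8].

- There are a finite-dimensional real vector space $\mathfrak a$, a closed convex cone $\mathfrak a^+\subset\mathfrak a$ with nonempty interior, and a continuous Cartan projection $\kappa:\bar G\to\mathfrak a^+$.
- Every representation is a direct sum of irreducible ones, and has a multiset of restricted weights in $\mathfrak a^*$.
- An irreducible representation $\rho$ has a highest weight $\chi_\rho$, which dominates its other weights on $\mathfrak a^+$. For a suitable norm, $\log\|\rho(\gamma)\|=\chi_\rho(\kappa(\gamma))$. The highest weights span $\mathfrak a^*$.

It follows that $\kappa(\mu)=\lim\frac1n\int\kappa(\Theta^n)\,d\mu\in\mathfrak a^+$ exists for every invariant $\mu$, and that $\lambda_1(\rho\circ\Theta,\mu)=\chi_\rho(\kappa(\mu))$ for irreducible $\rho$.

Let $\omega_1,\dots,\omega_d$ be the weights of $V$, with multiplicity. The weights of $\wedge^qV$ are the sums $\omega_I=\sum_{i\in I}\omega_i$ with $|I|=q$. Decomposing $\wedge^qV$ into irreducible summands gives, for ergodic $\mu$,
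$$\lambda_1(\wedge^q\Theta,\mu)=\max_{|I|=q}\omega_I(\kappa(\mu)).$$

Let $\mu$ be an ergodic equilibrium state for $\varphi^s$. Choose $a\in\mathfrak a^+$ at which distinct functionals $\omega_I$ take distinct values. Take $a$ so close to $\kappa(\mu)$ that every strict inequality between these functionals at $\kappa(\mu)$ also holds at $a$. Order the indices so that $\omega_i(a)$ is non-increasing. Let $I$ consist of the first $\lfloor s\rfloor$ indices and $J$ of the first $\lceil s\rceil$.

Then $\omega_I$ is the only functional among the weights of $\wedge^{\lfloor s\rfloor}V$ that is maximal at $a$. So it is the highest weight of an irreducible summand. By the choice of $a$, it is also maximal at $\kappa(\mu)$. The same statements hold for $\omega_J$ and $\wedge^{\lceil s\rceil}V$. Hence, with $t=s-\lfloor s\rfloor$, the functional
$$\nu\mapsto h(\nu)+(1-t)\,\omega_I(\kappa(\nu))+t\,\omega_J(\kappa(\nu))$$
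is at most the $\varphi^s$ functional, with equality at $\mu$. By Proposition 6.2, applied to the two summands, it has a unique maximiser.

Thus the pair $I\subset J$ determines $\mu$. There are $(d-\lfloor s\rfloor)\binom d{\lfloor s\rfloor}$ such pairs. ∎

*Proof of the Corollary.* A Markov partition gives a bounded-to-one Hölder coding of the repeller by an irreducible one-sided subshift of finite type. The pulled-back tangent bundle is Hölder trivial. The inverse transpose of $Df$ is then an invertible one-sided cocycle $A$, and $\varphi^s(A^n)$ equals $\varphi^s((Df^n)^{-1})$ up to a bounded factor.

The pressure of this potential is continuous and strictly decreasing in $s$. The ergodic measures of maximal Lyapunov dimension are the projections of the ergodic equilibrium states at its zero. Apply Theorem B, using part 1 if that zero is an integer, and note that $(d-q)\binom dq=d\binom{d-1}q$. ∎

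## 7. Proof of Theorem C

The example uses small shears to exchange the expanding and contracting directions, as in Bocker–Viana [BV]. Put $a=2m$ and
$$\Delta=\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix},\qquad U_n=\begin{pmatrix}1&a^{-n}\\0&1\end{pmatrix},\qquad L_n=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\begin{pmatrix}1&0\\-a^{-n}&1\end{pmatrix},$$
for $n\in\mathbb N\cup\{\infty\}$, with $a^{-\infty}=0$.

Given $x\in\{1,\dots,m\}^{\mathbb Z}$, let $n$ be the length of the maximal run of equal symbols that contains position $0$. Define $A(x)=L(x)\Delta U(x)$, where:

- $U(x)=U_n$ if position $0$ is the first in its run, and $U(x)=\mathrm{Id}$ otherwise;
- $L(x)=L_n$ if position $0$ is the last in its run, and $L(x)=\mathrm{Id}$ otherwise.

Suppose that $x$ and $y$ agree on $[-r,r]$, where $r\ge1$. Then they agree on whether $0$ is first or last in its run. If it is, their run lengths are equal or both exceed $r$. So $\|A(x)-A(y)\|=O(a^{-r})$, and $A$ is Hölder.

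At a fixed point $A=\Delta$, so the corresponding Dirac mass has $h+\lambda_1=\log 2m$.

The product of the cocycle along a complete run of length $n$ is
$$L_n\Delta^nU_n=\begin{pmatrix}1&0\\a^n&1\end{pmatrix}.$$
Let $\mu$ be ergodic and not carried by a fixed point. Almost surely all runs are finite, and by Birkhoff's theorem the successive run lengths satisfy $n_i=o(i)$. The product along the first $r$ complete runs has norm at most $1+\sum_{i\le r}a^{n_i}=e^{o(r)}$. Hence $\lambda_1(A,\mu)=0$, and $h(\mu)+\lambda_1(A,\mu)\le\log m<\log2m$. ∎
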